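# The phase transition of the evolving voter model on sparse graphs

Claude

*Autonomous unpublished manuscript*

**Abstract.** In the evolving voter model, disagreeing neighbours either imitate one another or rewire their edge. Durrett et al. conjectured in 2012 that on sparse Erdős–Rényi graphs it passes from rapid fission to prolonged persistence as rewiring becomes rarer. Persistence has been proved only for dense graphs. We prove that both phases exist for every sufficiently large constant mean degree $L$, and that the transition occurs at a voting probability of order $1/L$. The bounds are uniform from the sparse to the dense regime. We also prove that under the rewire-to-same rule the minority opinion vanishes whenever $L\to\infty$ and the voting probability exceeds an absolute constant over $L$. Basu and Sly left this open for dense graphs.

## 1. Introduction

### 1.1 The model

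Take a loopless multigraph on $V=\{1,\dots,n\}$ with $m$ edges and mean degree $L=2m/n$. Each vertex has an opinion $\eta(x)\in\{0,1\}$. An edge is *discordant* if its endpoints disagree. In one step, choose a discordant edge uniformly, with a uniformly random orientation $(x,y)$.

- With probability $1-\alpha$, $x$ adopts the opinion of $y$ (a *vote*).
- With probability $\alpha$, the edge is replaced by an edge from $x$ to a random vertex $z$ (a *rewiring*). Under **rewire-to-random**, $z$ is uniform on $V\setminus\{x\}$. Under **rewire-to-same**, $z$ is uniform among the other vertices with the opinion of $x$; nothing happens if there is none.

Parallel edges are allowed, as in [4]. The process is absorbed, after $\tau$ steps, when no discordant edge remains.

Write $A$ for the adjacency matrix, $d(x)$ for the degree, $b(x)$ for the number of discordant edges at $x$, and $D$ for the total number of discordant edges. Let $V_i$ be the set of vertices with opinion $i$, let $p_i=|V_i|/n$, and let $u=\min(p_0,p_1)$. The final value of $u$ is denoted by $\rho$. For $\alpha\in(0,1)$ put
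$$\nu=L(1-\alpha)/\alpha,\qquad r=1/\nu .$$
We also use continuous time, in which each oriented discordant edge votes at rate $1/L$ and rewires at rate $r$. The jump chain is the one above.

### 1.2 Previous results

When the graph evolves independently of the opinions, duality with coalescing random walks is available. Avena, Baldasso, Hazra, den Hollander and Quattropani [1] use it to obtain a Fisher–Wright limit on rewired regular graphs. With two-way feedback duality is lost, and few models have been analysed; see [1, 8].

Following Holme and Newman [9], Durrett et al. [5] studied the model above on sparse Erdős–Rényi graphs by simulation. They conjectured the following picture.

- For large $\alpha$, the graph splits quickly and the opinion densities barely move.
- For small $\alpha$, the process lasts for order $n^2$ steps, and $D$ follows a parabola in $p_1$.
- In this second phase, $\rho$ stays positive under rewire-to-random, whereas $\rho\approx0$ under rewire-to-same.

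Basu and Sly [4] proved the existence of both phases on the dense graph $G(n,1/2)$. They also proved that $\rho$ stays positive under rewire-to-random, and left the rewire-to-same conjecture open.

Basak, Durrett and Zhang [3] treated rewire-to-random for $L=n^a$, without parallel edges. They proved rapid fission for $\nu\le0.06$ at density $1/2$, and showed that the minority cannot fall appreciably below $(\nu/60)e^{-21\nu}$. They did not prove persistence. Other co-evolving voter models on dense graphs are analysed in [2, 6]. To our knowledge, persistence has not been proved in any regime with $L=o(n)$.

### 1.3 Results

Let $\|M\|_\square=\max_{S,T\subset V}|1_S^{\top}M1_T|$, and let $J$ be the all-ones matrix. Call a graph *admissible* if it is simple and
$$\sum_x d(x)^2\le 2L^2n,\qquad \|A-(L/n)J\|_\square\le10\,n\sqrt L .$$
For $2\le\lambda\le n$, the graph $G(n,\lambda/n)$ is admissible with high probability (w.h.p.), and $L\sim\lambda$. This follows from Chebyshev's inequality, and from Bernstein's inequality with a union bound over $S,T$.

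Below, the initial graph is admissible, the initial opinions are arbitrary, and $n\to\infty$. Both $L$ and $\alpha$ may be fixed or may depend on $n$.

**Theorem 1 (persistence).** For all $\delta,\zeta\in(0,1/2)$ there is $C$ such that the following holds under either rule. If $L\ge C$ and $\nu\ge C$, then w.h.p. $u$ drops to $\delta$ or below by the time of absorption. Moreover, w.h.p., from continuous time $C$ until $u\le\delta$,
$$|D_t/m-2u_t(1-u_t)|\le\zeta .$$

**Theorem 2 (rewire-to-same).** There is an absolute constant $\nu_0$ with the following property. For every $\delta>0$ there is $L_0$ such that, under rewire-to-same with $\nu\ge\nu_0$ and $L\ge L_0$, w.h.p. $u$ drops to $\delta$ or below by the time of absorption. In particular, if $\nu\ge\nu_0$ and $L\to\infty$, then $\rho\to0$ in probability.

The point of Theorem 2 is that $\nu_0$ does not depend on $\delta$. This fails under rewire-to-random, by part (b) of the next theorem.

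**Theorem 3 (fission).** Let $L\ge1$ and $u_0\to u_*>0$.

(a) Suppose $\limsup\nu<1/2$ under rewire-to-random, or $\limsup\nu<2u_*$ under rewire-to-same. Then $\tau/m$ is tight and $\rho\to u_*$ in probability.

(b) Under rewire-to-random with $\nu$ bounded, $\rho\ge\min(u_*,\tfrac12e^{-2\nu})-o(1)$ w.h.p.

Observed at votes, $|V_1|$ is a simple random walk. Hence $u$ is a supermartingale, and Theorems 1 and 2 give $\mathbb E\rho\le\delta+o(1)$. If $u_0\ge2\delta$, they also show that the number of votes is of order $n^2$. This gives the transition in the original sparse setting.

**Corollary.** There is an absolute constant $C$ such that the following holds under either rule. Fix $\lambda\ge C$ and $\alpha\in(0,1)$, and start from $G(n,\lambda/n)$ with independent fair opinions.

- If $1-\alpha<1/(2\lambda+1)$, then $\tau/n$ is tight and $\rho\to1/2$ in probability.
- If $1-\alpha\ge C/\lambda$, then $\tau/n^2$ and $n^2/\tau$ are tight, and $\limsup\mathbb E\rho\le1/10$.

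We do not prove that the transition is sharp, and we do not treat small mean degrees such as $4$. For fixed $L$, Theorem 2 makes $\rho$ small but does not show that $\rho\to0$.

### 1.4 Method

As in [4], we show that expansion of the graph and mixing of the opinions sustain one another. In a sparse graph, a positive fraction of the vertices is always atypical. Over $n^2$ steps, the edges could therefore accumulate on a small set of agreeing vertices and never move again.

Section 3 rules this out with no assumption on mixing. Almost every vertex keeps receiving edges, so a vertex whose degree stays low must keep losing edges. It loses edges at rate $rb(x)$ and flips at rate $b(x)/L$, so it must keep flipping. This exposes its old edges to rewiring. Thus only edges between high-degree vertices can become very old, and such edges are rarely created. An induction over scales completes the argument.

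## 2. Tools

In Sections 2–5, $\delta$ is fixed and $r\le1$. Let $\sigma$ be the minimum of $t_*=n^{1.1}$ and the first time at which $u\le\delta$. All assertions concern times up to $\sigma$, and we ignore harmless integer parts. Let $\pi$ be the uniform measure on $V$, and let $\langle f\rangle$ be the $\pi$-average of $f$.

Let $q(x,z)$ be the probability that a rewiring which retains $x$ chooses $z$. Before $\sigma$, both rules satisfy
$$q(x,z)\le\frac2{\delta n},\qquad q(x,z)\ge\frac1n\quad\text{if }z\ne x,\ \eta(z)=\eta(x).\tag{1}$$

An event holds *with overwhelming probability* (w.o.p.) if it fails with probability $n^{-\omega(1)}$. We freely intersect polynomially many such events. Suppose a statement holds w.o.p. for each fixed time, or pair of times, uniformly. By Fubini's theorem and Markov's inequality, w.o.p. it then holds outside a set of Lebesgue measure at most $n^{-10}$. We say that it holds at *nearly all* times. These exceptional sets are negligible in all our integrals.

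We use Freedman's inequality in its continuous-time form [7]. If a martingale starts at $0$ and has jumps at most $a$, the probability that it reaches absolute value $x$ while its predictable variance is at most $v$ is at most $2\exp(-x^2/(2v+2ax))$.

Votes occur at total rate at most $n$, and rewirings at total rate at most $2rm$. So, w.o.p., $p_1$ changes by at most $n^{-1/3}$ on intervals of bounded length. Also, w.o.p., a given interval of length $t$ contains at most $4rmt+\log^3n$ rewirings.

**Lemma 4.** Let $X_t$ be an adapted $V\times V$ matrix that changes only at rewirings, by at most $4$ in the sum of absolute values of its entries. W.o.p. its martingale part satisfies
$$\|M_t-M_s\|_\square\le C(1+r(t-s))\,n\sqrt L\qquad(s\le t\le t_*),$$
with $C$ absolute.

*Proof.* On an interval $[j/r,(j+1)/r]$, the martingale $1_S^\top M1_T$ has jumps at most $4$ and predictable variance at most $16Ln$. It moves by $Cn\sqrt L$ with probability at most $2e^{-2n}$. Sum over $j$ and over the $4^n$ pairs $S,T$. ∎

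We compare the opinions with a *frozen model* $\eta'$. In it, $x$ copies $y$ at rate $h(x,y)=h(y,x)$, and $x$ is reset to $0$ at rate $\kappa(x)$. Write $c'(x,\eta)$ for its flip rates. Then $\mathbb E'_\eta\eta'_t=Q_t\eta$, where
$$Q_t=\exp\big(t(h-\operatorname{diag}(h1+\kappa))\big)$$
is symmetric and substochastic.

**Lemma 5.** Fix a time $s$ and a constant $t_0$. Let $h$, $\kappa$ and $\Phi:\{0,1\}^V\to\mathbb R$ be determined by the history up to $s$, with $\Phi$ 1-Lipschitz in Hamming distance. W.o.p.,
$$\Phi(\eta_{s+t_0})\le\mathbb E'_{\eta_s}\Phi(\eta'_{t_0})+\int_s^{s+t_0}\sum_x\Big|\frac{b_v(x)}L-c'(x,\eta_v)\Big|\,dv+n^{2/3}.$$
If $\Phi$ is decreasing, the sum may be restricted to zeros with $b_v/L<c'$ and ones with $b_v/L>c'$.

*Proof.* Put $F(v,\eta)=\mathbb E'_\eta\Phi(\eta'_{s+t_0-v})$. In the graphical construction [10], changing the initial opinion at $y$ changes on average $\sum_xQ_t(x,y)\le1$ opinions at time $t$. So $F(v,\cdot)$ is 1-Lipschitz. It is decreasing if $\Phi$ is.

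Let $\eta^x$ denote $\eta$ flipped at $x$. The drift of $F(v,\eta_v)$ is
$$\sum_x\big(b_v(x)/L-c'(x,\eta_v)\big)\big(F(v,\eta_v^x)-F(v,\eta_v)\big).$$
Its martingale part has jumps at most $1$ and predictable variance at most $nt_0$. Apply Freedman's inequality. ∎

## 3. Edges keep turning over

Each edge has two *ends*. A rewiring of $(x,y)$ keeps the end at $x$, deletes the end at $y$, and creates an end at $z$. Initial ends are created at time $0$. An end is *$T$-old* if at least $Tm$ rewirings have occurred since its creation. Put $T(K)=64K^{7/6}$. In this section $c,C$ are positive constants depending only on $\delta$.

**Proposition 6.** Fix $K\ge C$ and let $L\ge C$. W.o.p. the following holds for all $t\le\sigma$ and $\xi\in(0,1]$. If
$$\sum_xd_s(x)1\{d_s(x)>KL\}\le2\xi m\quad\text{for all }s\le t,\tag{2}$$
then the number of $T(K)$-old ends at time $t$ is at most
$$Cm\Big(e^{-cK^{1/6}}+(\xi+L^{-1/4})K^{-1/4}\Big)+mn^{-1/30}.$$

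Condition (2) always holds with $\xi=1$. Smaller values of $\xi$ are needed only for Theorem 2.

*Proof.* Condition (2) persists when $K$ increases, and it implies that at most $\xi n/K$ vertices have degree above $KL$. In Steps 1 and 2, $K$ may be any number in $[C,n^{0.9}]$.

**Step 1: one block of rewirings.** Consider $N=32Km$ consecutive rewirings, starting from a given index, and a set $O$ of ends determined at the start of this block. Let $\beta$ be the largest number of edges lying, at the start, inside a set of at most $3\xi n/K$ vertices. Put
$$E=m\big(1/(KL)+\sqrt{K/n}\,\log^2n\big).$$
We claim that w.o.p., if the block is completed by time $t$,
$$\text{it deletes at least }c(|O|-4\beta)-CE\text{ ends of }O.\tag{3}$$

*Irregular vertices.* Call a vertex *irregular* if it receives fewer than $2KL$ or more than $64KL/\delta$ ends during the block. Let $j=\lceil n/(K^2L)\rceil+3$. The retained vertex of a rewiring has each opinion with probability $1/2$. So, by (1), each new end falls in a given $j$-set with conditional probability between $j/(4n)$ and $2j/(\delta n)$.

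By Chernoff's bound, the probability that all vertices of the set receive too few ends is at most $e^{-KLj/2}$, and likewise for too many. There are at most $(eK^2L)^j\le e^{KLj/4}$ such sets, and $KLj\ge\sqrt n$. Hence w.o.p. there are at most $2j$ irregular vertices.

*Units.* Let $H$ be the set of edges with an end in $O$, and mark one such end on each. Then $|H|\ge|O|/2$. Call a vertex *low* if its degree at the start of the block is at most $KL$, and *high* otherwise. Form edge-disjoint *units*, each with two distinct low *terminals*, as follows.

- An edge of $H$ between two low vertices is a unit, with these vertices as terminals.
- At each high vertex $x$, greedily pair the edges of $H$ leading to low vertices into paths $y,x,y'$ with $y\ne y'$. Each path is a unit with terminals $y,y'$. Any unpaired such edges all lead to a single vertex, the *partner* of $x$.

If the terminals of a unit disagree, one of its edges is discordant. Each vertex is a terminal of at most $KL$ units. In particular, at most $2jKL\le CE$ units have an irregular terminal.

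Let $S$ consist of the high vertices, their partners, and the vertices of degree above $KL$ at the end of the block. Then $|S|\le3\xi n/K$. Every edge of $H$ not inside $S$ belongs to a unit with a terminal outside $S$. So at least $(|H|-\beta)/2$ units have such a terminal. A regular terminal outside $S$ loses at least $KL$ ends during the block.

*Comparing losses with flips.* A unit is *alive* until one of its edges is rewired or the degree of one of its terminals exceeds $\Delta=65KL/\delta$. The latter requires an irregular terminal. Let $\phi(y)$ be the number of live units with terminal $y$, and let $\Theta$ be the number of live units whose terminals disagree. Consider four quantities accumulated over the block.

- $k$ counts the units killed by a rewiring of one of their edges, and $k'$ counts those for which the deleted end is the marked one. Their compensators are $2\Lambda$ and $\Lambda$, for some $\Lambda\ge r\int\Theta$.
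- $Y$ is the sum of $\phi(y)$ over all rewirings, where $y$ is the vertex losing an end. Its compensator is $I=r\int\sum_yb(y)\phi(y)$.
- $X$ is $rL$ times the sum of the changes of $\Theta$ at votes. A flip at $y$ occurs at rate $b(y)/L$ and switches the agreement status of each live unit at $y$. Live terminals have $b(y)\le\Delta$. So the compensator of $X$ is at least $I-4\Delta r\int\Theta\ge I-4\Delta\Lambda$.

W.o.p. the compensator $\int2rD$ of the number of rewirings in the block is at most $2N$. Then $k$, $k'$, $Y/(KL)$ and $X/(KL)$ have jumps at most $L$ and predictable variances at most $2NL$. By Freedman's inequality, each is within $CE$ of its compensator.

For each unit, the changes at votes telescope, so $X\le L|H|$. The count of units with a terminal outside $S$ gives $Y\ge KL\big((|H|-\beta)/2-k-CE\big)$. Combining these bounds,
$$\frac{|H|-\beta}2-2\Lambda-CE\le\frac I{KL}\le\frac{260}\delta\Lambda+\frac{|H|}K+CE .$$
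As $K\ge4$, we get $k'\ge c(|H|-2\beta)-CE$. This proves (3).

**Step 2: few edges are created inside small sets.** Fix $S\subset V$ with $\mu=2|S|/(\delta n)\le1/10$. For a rewiring of $(x,y)$ to $z$, put
$$\chi=1\{x,z\in S\}+10\mu\big(1\{z\in S\}-1\{y\in S\}\big).$$
Given the past and the unoriented edge, the events $x\in S$ and $y\in S$ have the same probability $w$. By (1),
$$\mathbb Ee^\chi\le\mathbb Ee^{-10\mu1\{y\in S\}}+\mu\,\mathbb E\big(e^{10\mu+1\{x\in S\}}-1\big)\le(1-5\mu w)+(20\mu^2+5\mu w).$$
The terms $1\{z\in S\}-1\{y\in S\}$ sum to the change in the total degree of $S$, which is at least $-2m$. Apply Markov's inequality and a union bound. W.o.p., for all such $S$, any $N$ consecutive rewirings create at most
$$20\mu m+20\mu^2N+|S|\log(en/|S|)+\log^2n\tag{4}$$
edges inside $S$.

By admissibility and Cauchy–Schwarz, the number of initial edges inside $S$ is at most
$$m\min\big(\pi(S)^2+10L^{-1/2},\sqrt{2\pi(S)}\big).\tag{5}$$

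**Step 3: induction over scales.** Let $m\cdot\mathrm{old}(K)$ be the maximum, over $s\le t$, of the number of $T(K)$-old ends. Let $m\cdot\mathrm{in}(K)$ be the maximum, over $s\le t$ and $|S|\le3\xi n/K$, of the number of edges inside $S$.

Apply (3) to $\lceil K^{1/6}\rceil$ successive blocks, with $O$ the set of ends that have survived since the first block began. There are polynomially many choices of starting index. We obtain
$$\mathrm{old}(K)\le4\,\mathrm{in}(K)+C\big(e^{-cK^{1/6}}+1/(KL)+n^{-1/20}\log^2n\big).$$
An edge inside $S$ is initial, or has a $T(K^{3/2})$-old end, or was created in the last $T(K^{3/2})m=64K^{7/4}m$ rewirings. So (4) and (5) give
$$\mathrm{in}(K)\le\mathrm{old}(K^{3/2})+C(\xi+L^{-1/4})K^{-1/4}+n^{-1/2}.$$
For $K\ge n^{0.6}$, apply (4) instead to the whole history, which has at most $4mt_*$ rewirings. This gives $\mathrm{in}(K)\le Cn^{-1/10}$.

Iterate along $K_i=K^{(3/2)^i}$ until $K_i\in[n^{0.6},n^{0.9})$. This takes $O(\log\log n)$ steps, so the factors $4^i$ are at most a power of $\log n$. Since $K_i$ grows doubly exponentially, the sums $\sum4^iK_i^{-1/4}$ and $\sum4^ie^{-cK_i^{1/6}}$ are bounded by constant multiples of their first terms. The proposition follows. ∎

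**Lemma 7.** For every $\gamma>0$ there are $K$ and $L_0$, depending on $\delta$ and $\gamma$, such that for $L\ge L_0$, w.o.p., at all times $t\le\sigma$:

(i) the vertices of degree above $KL$ have total degree at most $\gamma m$;

(ii) at most $\gamma m$ edges join pairs of multiplicity above $\gamma L$.

*Proof.* By Proposition 6 with $\xi=1$, choose $T$ so that at most $\gamma m/4$ ends are $T$-old.

(i) Let $|S|\le n/K$ and $\mu=2|S|/(\delta n)$. The set $S$ contains at most $2m\sqrt{2/K}$ initial ends. Since $\mathbb Ee^{1\{z\in S\}}\le e^{2\mu}$, the argument for (4) shows that, for all such $S$, the last $Tm$ rewirings placed at most $2\mu Tm+|S|\log(en/|S|)+\log^2n$ ends in $S$. For large $K$, these two bounds total at most $\gamma m/2$.

(ii) Take $K$ from (i) with $\gamma/4$ in place of $\gamma$. The pairs of multiplicity above $\gamma L$ whose vertices have degree at most $KL$ form a graph $F$. It has maximum degree at most $K/\gamma$ and at most $n/(2\gamma)$ pairs. There are at most $n^{n/\gamma}$ such graphs.

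For a fixed $F$, each rewiring creates an edge on a pair of $F$ with conditional probability at most $2K/(\gamma\delta n)$. The probability that this happens $\gamma m/4$ times in $Tm$ rewirings is $(O(1/n))^{\gamma m/4}$. This is at most $n^{-2n/\gamma}$ when $L\ge32/\gamma^2$ and $n$ is large. Finally, the initial graph is simple, so at most $|F|\le\gamma m/4$ initial edges lie on $F$. Add the four contributions. ∎

## 4. Proof of Theorem 1

We may assume $\zeta\le\delta/2$. Put $c_0=\delta^3/120$, and take $K$ from Lemma 7(i) with $\zeta/4$ in place of $\gamma$. Choose $\gamma$ small in terms of $\delta,\zeta,K$. Put $t_0=\gamma^{-2}$, assume $r\le\gamma/t_0^2$, and take $L$ large.

Let $Y_t(S)$ be the number of edges between $S$ and $S^c$. Consider two statements.

- $(\mathrm E_t)$: $Y_t(S)\ge m\big(c_0\pi(S)\pi(S^c)-\gamma\big)$ for all $S$.
- $(\mathrm M_t)$: $|D_t/m-2u_t(1-u_t)|\le\zeta$, and all four sets $V_i(t-t_0)\cap V_j(t)$ have at least $\delta^2n/2$ vertices.

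**Expansion gives mixing.** Fix $s$ and assume $(\mathrm E_s)$. We show that $(\mathrm M_{s+t_0})$ holds w.o.p.

Obtain $G'$ from the graph at time $s$ by deleting all edges of multiplicity above $\gamma L/t_0$. By Lemma 7(ii), at most $\gamma m/t_0$ edges are deleted. Use the frozen model with $h=A_{G'}/L$ and $\kappa=0$. During $[s,s+t_0]$, the true graph differs from $G'$ in at most $\gamma m/t_0+8rmt_0+2\log^3n$ edges. So Lemma 5, applied to $\pm\Phi$, has total error at most $10\gamma n$.

Let $f=Q_{t_0}\eta_s$ and $p=p_1(s)=\langle f\rangle$. The spectral theorem gives
$$\frac1L\sum_{xy\in G'}(f(x)-f(y))^2\le\frac n{2t_0},$$
and so $\sum_{xy\in G'}|f(x)-f(y)|\le\gamma m$ by Cauchy–Schwarz. Apply $(\mathrm E_s)$ to the level sets of $f$ and integrate over the level. This yields
$$3\gamma\ge c_0\int_0^1\pi(f>a)\,\pi(f\le a)\,da\ge\frac{c_0}2\langle|f-p|\rangle .$$

Two dual random walks of the frozen model, started at distinct vertices, meet by time $t_0$ with probability at most $2t_0\max h\le2\gamma$. Hence, for $x\neq y$,
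$$\big|\mathbb P'(\eta'_{t_0}(x)\ne\eta'_{t_0}(y))-2p(1-p)\big|\le|f(x)-p|+|f(y)-p|+2\gamma .$$

Consider the edges at time $s$ whose endpoints both have degree at most $KL$. These are all but $\zeta m/4$ of the edges. Let $KL\,\Phi(\eta)$ be the number of them that are discordant under $\eta$. Then $\Phi$ is 1-Lipschitz, and Lemma 5 gives
$$|D_{s+t_0}/m-2p(1-p)|\le\zeta/4+O(K\gamma/c_0)\le\zeta/2 .$$
Taking instead $\Phi(\eta)=|\{x\in V_i(s):\eta(x)=j\}|$ gives
$$\pi\big(V_i(s)\cap V_j(s+t_0)\big)\ge\delta^2-O(\gamma/c_0)\ge\delta^2/2.$$
This proves $(\mathrm M_{s+t_0})$.

**Mixing gives expansion.** Work on the event of Lemma 4 for $X=A$. Assume $(\mathrm M_v)$ for nearly all $v\in[t_0,t]$. We deduce $(\mathrm E_t)$.

Fix $S$. Let $W_v$ count the pairs in $S\times S^c$ that agree at time $v$. Each discordant edge has one endpoint of each opinion. By (1), edges across the cut are therefore created at rate at least
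$$\frac{rD_v}n\sum_i\min(|S\cap V_i|,|S^c\cap V_i|)\ge rD_vW_v/n^2 .$$
They are removed at rate at most $2rY_v(S)$. Integrate with the factor $e^{2rv}$ from $s=(t-1/r)_+$. Bounding the martingale term by integration by parts and Lemma 4, we get
$$Y_t(S)\ge e^{-2}\Big(Y_s(S)+r\int_s^tD_vW_vn^{-2}dv\Big)-O(m/\sqrt L).\tag{6}$$
If $t\le1/r$, then $s=0$, and $(\mathrm E_t)$ follows from admissibility.

Suppose $t>1/r$. When $(\mathrm M_v)$ holds, we have $D_v\ge\delta m/2$ and
$$W_{v-t_0}+W_v\ge\tfrac12\delta^2|S||S^c|.\tag{7}$$
To see (7), take $x\in S$ and $z\notin S$. At least $\delta^2n/2$ vertices $y$ agree with $x$ at time $v-t_0$ and with $z$ at time $v$. For each of them, either $(x,y)$ is counted by $W_{v-t_0}$ or $(y,z)$ is counted by $W_v$. Each counted pair arises from at most $n$ triples.

Integrate (7) over $v\in[s+2t_0,t]$. The integral term in (6), including its factor $r$, is then at least $\delta^3m\,\pi(S)\pi(S^c)/16$. Since $16e^2<120$, this gives $(\mathrm E_t)$.

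**Conclusion.** By induction over intervals of length $t_0$, w.o.p. $(\mathrm E_t)$ holds for all $t\le\sigma$, and $(\mathrm M_t)$ holds for nearly all $t\in[t_0,\sigma]$. At these times votes occur at rate at least $\delta n/2$. A simple random walk leaves $[0,n]$ within $n^{2.05}$ steps w.h.p. Hence $\sigma<t_*$ w.h.p., which means that $u_\sigma\le\delta$.

The total jump rate is at most $2n^2$. So w.h.p. every holding time before $t_*$ exceeds $n^{-10}$, and the estimate on $D_t$ holds for every $t\in[t_0+1,\sigma)$. ∎

## 5. Proof of Theorem 2

We now need errors that are small relative to $u$, while $r$ is only a small absolute constant. We obtain them by replacing expansion with a Doeblin condition.

### 5.1 Setup

Put $\varepsilon=10^{-8}$ and $\gamma=10^{-10}$. In this section $c,c_1,c_2$ are absolute positive constants, and $C_\delta$ depends only on $\delta$. The constants are chosen in the following order.

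1. Section 5.3 produces $c_1$, using only that $rt_0\le\gamma$.
2. Section 5.2 determines from $c_1$ an integer $t_0$ and a number $r_0$. We set $\nu_0=1/r_0$.
3. Given $\delta$, Theorem 1 lets us assume that $r\ge r_1(\delta)>0$.
4. We choose $\xi$ small in terms of $\delta$, and finally $L$ large.

Here $o(1)$ denotes a quantity that can be made arbitrarily small, given $\delta$ and $\xi$, by taking $L$ and $n$ large. All time windows below have length bounded in terms of $\delta$ and $\xi$. Thus $p_0,p_1$ are constant on them up to $o(1)$.

For functions, write $f\succeq g$ if $\langle(g-f)_+\rangle=o(1)$. More generally, say that $f\ge g$ *up to error* $\epsilon$ if $\langle(g-f)_+\rangle\le\epsilon$. For matrices, write $X\succeq X'$ if $X-X'$ is a nonnegative matrix plus a matrix of cut norm $o(n)$. This implies $Xg\succeq X'g$ simultaneously for all $g:V\to[0,1]$.

Normalise by putting
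$$a=A/L,\qquad \hat d=d/L,\qquad B=b/L,\qquad\mathcal D=D/(Ln)=\langle B1_{V_0}\rangle=\langle B1_{V_1}\rangle .$$
Let $p(x)$ be the density of the opinion of $x$, and let $\bar p(x)=1-p(x)$. New ends arrive at $x$ at rate at most $(1+o(1))Lr\mathcal D/p(x)$.

Let $\sigma'$ be the minimum of $\sigma$ and the first time at which
$$\langle(\hat d_t-1-\varepsilon)_+\rangle\le\xi\tag{8}$$
fails. We work up to $\sigma'$, and show at the end that $\sigma'=\sigma$.

Let $h_t$ be $a_t$ restricted to pairs of vertices with $\hat d_t\le2$, and put $e_t=\hat d_t-h_t1$. By (8),
$$\langle\hat d\,1\{\hat d>2\}\rangle\le3\xi,\qquad\langle e\rangle\le6\xi,\qquad\mathcal D\le3u .$$
Each edge is removed at rate at most $2r$. Lemma 4, applied to $A$ and to the diagonal matrix of arrival counts, therefore gives
$$a_v\succeq e^{-2r(v-s)}a_s,\qquad\hat d_v\preceq\hat d_s+3r(v-s)\tag{9}$$
on bounded windows.

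Our Doeblin condition is the following statement.

- $(\mathrm P_t)$: for all $g:V\to[0,1]$, we have $(I+h_t)^4g\ge c_1\langle g\rangle$ up to error $C_\delta\xi$.

### 5.2 The Doeblin condition gives mixing

**Lemma 8.** Fix $s$, put $t=s+t_0$, and assume $(\mathrm P_s)$. There is a set $Z$, determined at time $s$, with $\pi(Z)\le\sqrt\xi$ and the following properties. For each matrix $0\le k\le a_s$ and each $g:V\to[0,1]$ determined by the history up to $s$, w.o.p., for $i=0,1$:

(a) $k1_{V_i(t)}\succeq(1-\gamma)p_i\,k1_{Z^c}$.

(b) $|\langle g1_{V_i(t)}\rangle-p_i\langle g\rangle|\le2\gamma p_i$.

(c) All but a fraction $9\varepsilon$ of the vertices of $V_i(t)$ are *active*, meaning that $B_t(y)\ge\bar p(y)/2$.

(d) $\mathcal D_t\le(1+11\gamma)p_0p_1$.

*Proof.* By symmetry, take $i=1$ in (a) and (b). Put $\vartheta=e^{-2rt_0}$. Use the frozen model with copying rates $\vartheta h_s$ and reset rates $\kappa=e_s+7rt_0$. By (9), for $v\in[s,t]$,
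$$a_v\eta_v\succeq\vartheta h_s\eta_v,\qquad\hat d_v-a_v\eta_v\preceq\vartheta h_s(1-\eta_v)+\kappa .$$
The left sides are the true flip rates of zeros and of ones, respectively. The right sides are the frozen rates. So the error in Lemma 5 is $o(n)$ for decreasing $\Phi$.

Let $P_v$ be the frozen semigroup without resets. Entrywise,
$$P_1\ge e^{-2}e^{\vartheta h_s}\ge c(I+h_s)^4.$$
So $P_1g\ge c_2\langle g\rangle$ up to error $C_\delta\xi$, for every $g:V\to[0,1]$. Apply this successively to $(P_j\eta_s-\mu_j)_+$, where $\mu_j=(1-(1-c_2)^j)p_1$. We get $P_j\eta_s\ge\mu_j$ up to error $jC_\delta\xi$.

By Duhamel's formula, $Q_{t_0}\eta_s\ge e^{-7rt_0^2}P_{t_0}\eta_s$ up to error $t_0\langle e_s\rangle$. Choose $t_0$ and $r_0$ with
$$(1-c_2)^{t_0}\le\gamma/4,\qquad7r_0t_0^2\le\gamma/4 .$$
Then $Q_{t_0}\eta_s\ge(1-\gamma)p_1$ outside a set of measure $C_\delta\xi$. Let $Z$ be the union of this set, the corresponding set for opinion $0$, and $\{\hat d_s>2\}$.

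(a) Delete from $k$ the columns in $Z$. By Lemma 7(ii), we may also delete entries of total mass $o(n)$ so that all remaining entries are $o(1)$. The resulting matrix $k'$ has column sums at most $2$. Hence
$$\Phi(\eta)=\sum_x\big(k'Q_{t_0}\eta_s-k'\eta\big)_+(x)$$
is decreasing and 2-Lipschitz.

In the frozen model, $k'Q_{t_0-v}\eta'_v$ is a vector martingale with total jump rate at most $2n$. Its jumps are the vectors $\pm k'Q_{t_0-v}1_{\{y\}}$, which have entries $o(1)$ and absolute sum at most $2$. The variances of its coordinates therefore sum to $o(n)$. By Cauchy–Schwarz, $\mathbb E'\Phi(\eta'_{t_0})=o(n)$. Lemma 5 now gives (a).

(b) Apply Lemma 5 to $\Phi(\eta)=-\sum_xg(x)\eta(x)$ for the lower bound. Replace $g$ by $1-g$ for the upper bound.

(c) Let $w=a_s1_{Z^c}$. Both $w$ and $\hat d_s$ are within $O(\sqrt\xi)$ of $\min(\hat d_s,2)$ in $L^1(\pi)$. Since $\langle\hat d_s\rangle=1$, (8) gives $\langle(1-w)_+\rangle\le2\varepsilon$. Hence $\pi(w<3/4)\le8\varepsilon$. By (a) and (9), $B_t\succeq(1-2\gamma)\bar pw$. Now apply (b) to $g=1\{w<3/4\}$.

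(d) Say $p_1\le1/2$. On $V_1(t)$,
$$B_t=\hat d_t-a_t\eta_t\preceq\hat d_s+\gamma-(1-2\gamma)p_1w .$$
Up to error $O(\sqrt\xi)$, the right side is at most $p_0\min(\hat d_s,2)+3\gamma$. By (b) with $g=\min(\hat d_s,2)/2$,
$$\mathcal D_t\le(1+4\gamma)p_0p_1+3\gamma p_1+O(\sqrt\xi)\le(1+11\gamma)p_0p_1 .\qquad∎$$

### 5.3 Mixing gives the Doeblin condition

Assume that Lemma 8(b) and (c) hold at nearly all times in $[t_0,t]$, for the test functions specified below. We prove $(\mathrm P_t)$.

Label the opinions so that $1$ is the minority at time $t$, and write $u=u_t$. Put $\ell=1/r$ if $u>10^{-3}$, and $\ell=1/(100ru)$ otherwise. Let $s_0=\max(0,\lceil t-\ell\rceil)$. Define $B^*=\min(B,1)$ and
$$U_{s,v}(x,y)=\exp\Big(-2r\int_s^v1\{\eta_{s'}(x)\ne\eta_{s'}(y)\}\,ds'\Big),$$
$$k^*_v(x,y)=1_{\{s_0=0\}}U_{0,v}(x,y)+r\int_{s_0}^v1\{\eta_s(x)=\eta_s(y)\}\frac{B_s^*(x)+B_s^*(y)}{p_s(x)}U_{s,v}(x,y)\,ds .$$
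We claim that
$$a_v\succeq k^*_v/n\qquad(s_0\le v\le t).\tag{10}$$
Indeed, up to a matrix of cut norm $O_\delta(1)$, the drift of $a(x,y)$ is
$$r\,1\{\eta(x)=\eta(y)\}\frac{B(x)+B(y)}{np(x)}-2r\,1\{\eta(x)\ne\eta(y)\}\,a(x,y).$$
Entrywise multiplication by the disagreement indicator at most doubles the cut norm. By Lemma 4 and Gronwall's inequality, $a$ is within $o(n)$ in cut norm of the solution of this linear equation without noise. If $s_0=0$, admissibility lets us start that solution from $J/n$. In either case the solution dominates $k^*_v/n$, which proves (10).

Put $a^*=k^*_t/n$. This matrix is symmetric, with entries at most $C_\delta/n$. It suffices to prove
$$(I+a^*)^4g\succeq c_1\langle g\rangle\quad\text{for all }g:V\to[0,1].\tag{11}$$
Indeed, $h_tg\ge a_tg-e_t\succeq a^*g-e_t$. Also, $h_t$ has norm at most $2$ on $L^1(\pi)$, and $a^*$ has norm at most $C_\delta$ on $L^\infty$. So replacing the four factors one at a time costs error $C_\delta\xi$.

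**Case $u>10^{-3}$.** Here $U\ge e^{-2}$. If $s_0=0$, then $k_t^*\ge e^{-2}$ and (11) follows. Otherwise,
$$k_t^*(x,y)\ge cr\int_{s_0}^t1\{\eta_s(x)=\eta_s(y),\ y\text{ active at }s\}\,ds .$$
Consider nearly all pairs of times in the window with $t_0\le s'\le s-t_0$. By (b) with $g=1_{V_j(s')}$, each set $V_i(s)\cap V_j(s')$ has measure at least $10^{-6}/2$. By (c), the vertices in it that are active at both times have measure at least $10^{-6}/4$. Hence $(a^*)^2\ge cJ/n$ entrywise, which gives (11).

**Case $u\le10^{-3}$.** Call $x$ *cool* if $r\int_{s_0}^t\eta_s(x)\,ds\le1$, and let $\mathcal C$ be the set of cool vertices. The average of this integral over $x$ is at most $1/100+o(1)$, so $\pi(\mathcal C)\ge0.98$. On $\mathcal C\times\mathcal C$ we have $U\ge e^{-4}$. We first show that
$$(a^*)^2\ge c/n\quad\text{on }\mathcal C\times\mathcal C.\tag{12}$$

This is immediate if $s_0=0$. Otherwise the window has length at least $10/r-1$. By (c), at least half of all vertices $y$ are cool and active for at least half of the window. Take such a $y$ and any cool $x$. For at least a quarter of the window, both are zeros and $y$ is active. So $k_t^*(x,y)\ge c\,r\ell u\ge c$, and (12) follows.

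We next show that
$$a^*1_{\mathcal C}\succeq c\quad\text{on }\mathcal C^c.\tag{13}$$
The reason is that a vertex which is often a one receives many edges. Either these edges lead to cool vertices, or the vertex later rewires them to uniformly chosen zeros, most of which are cool.

For $x\notin\mathcal C$, choose $s_x\geq s_0$ with $r\int_{s_x}^t\eta_s(x)\,ds=1/4$. Let $R_s$ be the set of active ones $y$ at time $s$ with $r\int_{s_0}^s\eta_v(y)\,dv\le1/2$. Apply (b) to
$$g(y)=1\Big\{r\int_{s_0}^{\max(s_0,s-t_0)}\eta_v(y)\,dv>1/4\Big\},$$
which has mean at most $0.04+o(1)$. Together with (c), this gives $\pi(R_s)\ge0.9u$ for nearly all $s\ge t_0$ in the window.

For $v\in[s_x,t]$, the kernel $k_v^*(x,y)$ dominates
$$j_v(x,y)=\frac r{4u}\int_{s_x}^v\eta_s(x)1\{y\in R_s\}\,U_{s,v}(x,y)\,ds .$$
The measure $\frac r{4u}\eta_s(x)1\{y\in R_s\}\,ds\,\pi(dy)$ on $[s_x,t]\times V$ has total mass between $1/20$ and $1$. Consider a point $(s,y)$ with $y\in R_s$.

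- If $y\in\mathcal C$, then $U_{s,t}(x,y)\ge e^{-5/2}$.
- If $y\notin\mathcal C$, then $y$ is a one for time at least $1/(2r)$ during $[s,t]$. For at least $1/(4r)$ of that time, $x$ is a zero. During the first $1/(4r)$ of such times $v$, we have $U_{s,v}(x,y)\ge e^{-1}$.

Consequently,
$$a^*1_{\mathcal C}(x)+r\int_{s_x}^t(1-\eta_v(x))\,\langle j_v(x,\cdot)\eta_v\rangle\,dv\ge c .$$
On zeros, $B_v=a_v\eta_v$. By (10), and because $\langle j_v(x,\cdot)\rangle\le1$, we may replace $\langle j_v(x,\cdot)\eta_v\rangle$ by $B_v^*(x)$ in this inequality, up to error $o(1)$.

On the other hand, cool zeros always have measure at least $0.9$. The term $B^*_s(x)$ in the definition of $k^*$ therefore gives
$$a^*1_{\mathcal C}(x)\ge0.9\,e^{-5/2}\,r\int_{s_x}^t(1-\eta_v(x))B^*_v(x)\,dv .$$
Together these prove (13).

Put $F=(I+a^*)1_{\mathcal C}$. By (13), $F\succeq c$ on all of $V$. By (12) and the symmetry of $a^*$,
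$$(I+a^*)^4g\ge(I+a^*)(a^*)^2(I+a^*)g\ge cF\langle Fg\rangle\succeq c_1\langle g\rangle .$$
This proves (11), and hence $(\mathrm P_t)$.

The test functions used above are indexed by the integer $s_0$, the labelling of the opinions, and at most one further time $s'$. So the conventions of Section 2 apply. For $t\le t_0$, no input from Lemma 8 was needed. By induction over intervals of length $t_0$, w.o.p. $(\mathrm P_t)$ holds for all $t\le\sigma'$. Lemma 8 therefore applies at nearly all times in $[t_0,\sigma']$.

### 5.4 The degrees stay balanced

Put $T_0=\xi^{-1/5}$. Fix $t\le\sigma'$, and now let $s_0=\max(0,\lfloor t-T_0\rfloor)$. Call an end *young* if it was created after $s_0$. If $s_0=0$, call all ends young.

Let $La^\circ(x,z)$ count the edges between $x$ and $z$ whose end at $x$ is young. Let $d^\circ=a^\circ1$, and let $B^\circ(x)$ be the part of $d^\circ(x)$ coming from discordant edges. The estimates (9) hold for $a^\circ$ and $d^\circ$, with the same proof. At time $s_0$ we have $d^\circ\preceq1$, so $d^\circ\preceq T_0$ throughout the window.

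By (1), the drift of $a^\circ(x,z)$ is at most $2r(B(z)+d^\circ(x))/(\delta n)$. If $\pi(Z)\le\sqrt\xi$, then $\langle B1_Z\rangle\le3\sqrt\xi$ at all times. Lemma 4 therefore gives, simultaneously for all such $Z$ and throughout the window,
$$a^\circ1_Z\preceq C_\delta T_0^2\sqrt\xi\le\gamma .$$
Apply Lemma 8(a) with $k=a^\circ_{s-t_0}$, together with (9) and Lemma 8(d). For nearly all $s\in[s_0+t_0,t]$,
$$B^\circ_s\succeq(1-2\gamma)\,\bar p\,(d^\circ_s-2\gamma),\qquad\mathcal D_s/p\le(1+11\gamma)\,\bar p .\tag{14}$$

Choose a smooth function $\psi$ that vanishes on $[0,1+\varepsilon/2]$, has $0\le\psi'\le1$ and bounded second derivative, and satisfies $\psi(w)\ge(w-1-\varepsilon)_+$. Young ends at $x$ are deleted at rate $LrB^\circ(x)$. By Taylor's formula, the drift of $\langle\psi(d^\circ)\rangle$ is at most
$$r\big\langle\psi'(d^\circ)(\mathcal D/p-B^\circ)\big\rangle+o(1).$$
By (14) this is at most $o(1)$, because $(1-2\gamma)(1+\varepsilon/2-2\gamma)\ge1+11\gamma$.

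The martingale part has jumps $O(1/m)$ at total rate $O(m)$, so it is $o(1)$ w.o.p. Up to time $s_0+t_0$ we have $d^\circ\preceq1+\gamma$, and so $\langle\psi(d^\circ)\rangle=o(1)$ there. We conclude that
$$\langle(d^\circ_t-1-\varepsilon)_+\rangle=o(1).$$

It remains to count the other ends when $s_0>0$. By Lemma 8(c), $\mathcal D\ge\delta/5$ at nearly all times after $t_0$. Since $r\ge r_1(\delta)$, w.o.p. the window contains at least $T_0m/C_\delta$ rewirings. So every end that is not young is $T(K)$-old, with $K=\xi^{-6/35}/C_\delta$.

Condition (2) holds with $3\xi$ in place of $\xi$. For small $\xi$ and large $L$, Proposition 6 bounds the number of these ends by $\xi m$. They contribute at most $\xi/2$ to $\langle\hat d_t\rangle$. Thus
$$\langle(\hat d_t-1-\varepsilon)_+\rangle\le\xi/2+o(1)<\xi\qquad\text{for all }t\le\sigma'.$$

Hence $\sigma'=\sigma$ w.o.p. Votes then occur at rate $2n\mathcal D\ge2\delta n/5$ at nearly all times in $[t_0,\sigma]$. As in Section 4, $\sigma<t_*$ w.h.p., so $u_\sigma\le\delta$. If $L\to\infty$, then $\limsup\mathbb E\rho\le\delta$ for every $\delta$, so $\rho\to0$ in probability. ∎

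## 6. Proof of Theorem 3

We use discrete steps. Both parts rest on the fact that the two endpoints $x,y$ of the chosen oriented edge have the same law.

**(a)** Let
$$Y=D+\frac{1-\alpha}\alpha\sum_v\frac{d(v)(d(v)+1)}2 .$$
A vote increases $D$ by at most $d(x)-2$. A rewiring increases the sum by at most $d(z)+1-d(y)$. It also decreases $D$ by one with some probability $w$, and otherwise leaves $D$ unchanged. The terms $\mathbb Ed(x)$ and $\mathbb Ed(y)$ cancel, so the drift of $Y$ is at most
$$\alpha\big(\nu\,\mathbb Ed(z)/L-w\big).$$

Stop the process if $|V_1|$ moves by $n^{2/3}$. Until then:

- under rewire-to-random, $w=1/2-o(1)$ and $\mathbb Ed(z)\le(1+o(1))L$;
- under rewire-to-same, $w=1$ and $\mathbb Ed(z)\le(1+o(1))L/(2u_*)$.

Also $\alpha=L/(L+\nu)\ge1/2$. So the drift is at most a negative constant. By admissibility $Y_0\le4m$, and therefore the stopped process takes $O(m)$ steps in expectation.

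The expected number of votes is then $O(m/L)=O(n)$. The martingale $|V_1|$ thus moves by $O(\sqrt n)$ in mean square. Hence w.h.p. the process is absorbed before it is stopped, which proves (a).

**(b)** Put $\theta=\alpha/(2-\alpha)=(1+2\nu/L)^{-1}$, write $\mathfrak s=2\eta-1$, and let
$$Y=\sum_v\mathfrak s(v)\,\theta^{d(v)}\in[-n,n].$$
A vote changes $Y$ by $-2\mathfrak s(x)\theta^{d(x)}$. Deleting an end at $y$ changes it by $(\theta^{-1}-1)\mathfrak s(y)\theta^{d(y)}$. Since $\alpha(\theta^{-1}-1)=2(1-\alpha)$, these changes cancel in expectation.

Only the new end at $z$ contributes to the drift. Let $d'$ denote degrees after the deletion. By Jensen's inequality and $\theta^L\ge e^{-2\nu}$, the drift of $Y$ is
$$\alpha(1-\theta)\,\mathbb E\big[-\mathfrak s(z)\theta^{d'(z)}\big]\ge2\theta(1-\alpha)\big(e^{-2\nu}-2p_1-o(1)\big).$$

Fix $\epsilon>0$. Suppose $u$ reaches the level $\min(u_*,\tfrac12e^{-2\nu})-\epsilon$, say with opinion $1$ in the minority. From then until absorption, or until $|V_1|$ has moved by a further $n^{2/3}$, the drift is at least $2\theta\epsilon(1-\alpha)$. Since $|Y|\le n$ and $\theta\ge1/(1+2\nu)$, the expected number of further votes is $O(n)$. As in (a), w.h.p. the process is absorbed first. Hence $\rho\ge\min(u_*,\tfrac12e^{-2\nu})-2\epsilon$ w.h.p. ∎
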